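\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ep}{\mathbf e_p}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Progressions along small subgroups]{Progressions along small multiplicative subgroups and short exponential orbits}
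\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every dense subset of $\F_p$ contains the expected number of progressions $x,x+\theta_1^n,\dots,x+\theta_k^n$ with $n\le p^{\varepsilon}$, provided the $\theta_i$ and their ratios have order at least $p^\varepsilon$. Here $k$ and $\varepsilon>0$ are arbitrary. The same conclusion follows for $x,x+h,x+h^2,\dots,x+h^k$ with $h$ in any multiplicative subgroup of order at least $p^\varepsilon$, and for monomial progressions throughout the range of Bourgain's estimate for Mordell sums. The proof plays the additive relations among products in an orbit against a structure theorem for random arrays.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be prime, let $c_1,\dots,c_t,\theta_1,\dots,\theta_t\in\F_p^*$ and put
$$u(n)=(c_1\theta_1^n,\dots,c_t\theta_t^n).$$
For a finite set $V\subset\Z^t$, an integer $N\ge1$ and functions $f_v:\F_p\to\C$ with $|f_v|\le1$, consider the multilinear average
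\begin{equation}\label{eq:Lambda}
\Lambda_V=\frac1{pN}\sum_{x\in\F_p}\sum_{n=1}^N\prod_{v\in V}f_v(x+v\cdot u(n)).
\end{equation}
We ask how short the orbit can be if we are to have
\begin{equation}\label{eq:goal}
\Lambda_V=\prod_{v\in V}\E f_v+o(1)
\end{equation}
for every choice of the functions, where $\E f$ is the mean of $f$ on $\F_p$.

When $|V|=2$, this is a question about exponential sums. Bourgain, Glibichuk and Konyagin~\cite{BGK} obtained cancellation over all subgroups of order at least $p^\varepsilon$. Bourgain~\cite{Bou} then treated several exponentials under the conditions
\begin{equation}\label{eq:cond}
N\ge p^\varepsilon,\qquad \ord\theta_i\ge p^\varepsilon,\qquad \ord(\theta_i/\theta_j)\ge p^\varepsilon\quad(i\ne j),
\end{equation}
where $\ord$ denotes multiplicative order.

For $|V|\ge3$, the known results concern a parameter that runs over the whole field. Bourgain and Chang~\cite{BC} counted the progressions $x,x+y,x+y^2$; see Lewko~\cite{Lew} for recent work on this case. Peluse~\cite{Pel1} and Dong, Li and Sawin~\cite{DLS} dealt with two linearly independent polynomials, and Hong and Lim~\cite{HL} with two rational functions. Peluse~\cite{Pel2} obtained an asymptotic formula, with a power saving, for any number of fixed linearly independent polynomials. After a substitution $y\mapsto y^d$ these theorems apply to subgroups of bounded index. Their proofs difference or sum over the parameter in all of $\F_p$, and we know of no earlier result, even for $x,x+h,x+h^2$, that applies to all subgroups of order about $p^{1/2}$.

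In this paper we prove~\eqref{eq:goal} for progressions of every length in the full range~\eqref{eq:cond}.

Exponential sum bounds alone cannot be expected to give this, as a finite form of Ledrappier's example~\cite{Led} shows. Let $\alpha$ generate $\F_{2^d}^*$ and let $f(x)=(-1)^{\mathrm{Tr}(\alpha^x)}$ on $\Z/(2^d-1)\Z$. The pairs $(a,b)$ with $\alpha^a+\alpha^b=1$ have square root cancellation in all nontrivial exponential sums, these being Jacobi sums. Yet $f(x)f(x+a)f(x+b)=1$ for every such pair, while $f$ has mean close to zero. We show that a failure of~\eqref{eq:goal} would come from exact relations of this kind, and we use the multiplicative structure of the orbit to rule them out.

Throughout, $\ep(z)=\exp(2\pi iz/p)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For $h=(h_1,\dots,h_r)$ we put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_r}$, so that the Gowers norms are given by $\|f\|_{U^r}^{2^r}=\E_{x,h}\Delta_hf(x)$. Their basic properties can be found in~\cite{Tao}.

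\subsection{Main Results}
Call $V\subset\Z^t$ \emph{separated} if, on each subset of $V$ with at least two elements, some coordinate attains its maximum or its minimum at exactly one point.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ and let $V\subset\Z^t$ be separated and affinely independent. Then~\eqref{eq:goal} holds as $p\to\infty$, uniformly over all $c_i,\theta_i,N$ satisfying~\eqref{eq:cond} and all functions with $|f_v|\le1$.
\end{theorem}

The origin together with the standard basis vectors forms a separated set. So, under~\eqref{eq:cond}, every $\cA\subseteq\F_p$ of density $\alpha$ satisfies
$$\#\{(x,n):\ n\le N,\ \ x,x+\theta_1^n,\dots,x+\theta_t^n\in\cA\}=(\alpha^{t+1}+o(1))pN.$$
For example, this applies to $x,x+2^n,x+3^n,\dots,x+k^n$ with $n\le p^\varepsilon$ for almost all primes $p$. Indeed, a fixed rational $a/b>1$ has order at most $T$ modulo only $O(T^2)$ primes.

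Complete orbits give the following two results.

\begin{theorem}\label{thm:subgroup}
Let $\varepsilon>0$ and let $P_1,\dots,P_k\in\Z[Y]$ be linearly independent, with zero constant terms and distinct leading terms. Then, uniformly over subgroups $\cH\subseteq\F_p^*$ with $|\cH|\ge p^\varepsilon$ and functions with $|f_j|\le1$,
$$\frac1{p|\cH|}\sum_{x\in\F_p}\sum_{h\in\cH}f_0(x)\prod_{j=1}^kf_j(x+P_j(h))=\prod_{j=0}^k\E f_j+o(1).$$
\end{theorem}

\begin{theorem}\label{thm:monomial}
Let $\varepsilon>0$ and $k\ge1$. Suppose that the integers $d_1,\dots,d_k$ satisfy
$$\gcd(d_i,p-1)\le p^{1-\varepsilon},\qquad\gcd(d_i-d_j,p-1)\le p^{1-\varepsilon}\quad(i\ne j).$$
Then, uniformly over these exponents, over $c_j\in\F_p^*$ and over $|f_j|\le1$,
$$\frac1{p(p-1)}\sum_{x\in\F_p}\sum_{y\in\F_p^*}f_0(x)\prod_{j=1}^kf_j(x+c_jy^{d_j})=\prod_{j=0}^k\E f_j+o(1).$$
\end{theorem}

The main step is control by Gowers norms. It does not need affine independence.

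\begin{theorem}\label{thm:gowers}
Let $\varepsilon,\eta>0$ and let $V\subset\Z^t$ be finite and separated. There are $r$, $p_0$ and $\eta'>0$ such that $|\Lambda_V|\le\eta$ whenever $p\ge p_0$, condition~\eqref{eq:cond} holds and $\min_v\|f_v\|_{U^r}\le\eta'$.
\end{theorem}

Some conditions like~\eqref{eq:cond} are necessary. If $\theta_2=-\theta_1$, then $\theta_1^n=\theta_2^n$ for half of all $n$. If $N$ is a small multiple of $\log p$, then Dirichlet's theorem shows that~\eqref{eq:goal} fails already for $|V|=2$.

Our results have two limitations. The proof gives no explicit rate of convergence. It also leaves open affinely independent sets that are not separated, such as $\{0,(1,1,0),(1,0,1),(0,1,1)\}$.

The passage from a correlation to exact relations, in Sections~\ref{sec:sated} and~\ref{sec:relations}, uses the method of OpenAI's solution of Rokhlin's multiple mixing problem~\cite{OAI}. Saturating an array, absorbing one axis into the alphabet and extracting unimodular functions with constant product all appear there, and rest on Austin's sated extensions~\cite{Aus}. We prove the version that we need in full. The final contradiction in~\cite{OAI} uses the zero entropy of a single transformation, which is not available here. It is replaced by Lemma~\ref{lem:U} and Sections~\ref{sec:moves} and~\ref{sec:count}. Theorem~\ref{thm:main} is then deduced by Peluse's degree lowering method~\cite{Pel2,PP}; see also~\cite{Fra}.

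\section{Control by Gowers Norms}

\subsection{Reduction to random arrays}
Our only arithmetic input is the following result of Bourgain~\cite[Theorem~2]{Bou}, applied to the nonzero coordinates of $\xi$.

\begin{lemma}\label{lem:Bou}
For all $t$ and $\varepsilon>0$ there is $\delta>0$ such that, if $p$ is large and~\eqref{eq:cond} holds, then
$$\Bigl|\sum_{n=1}^N\ep(\xi_1\theta_1^n+\dots+\xi_t\theta_t^n)\Bigr|\le Np^{-\delta}\qquad(\xi\in\F_p^t\setminus\{0\}).$$
\end{lemma}

Fix a sequence of primes tending to infinity, with data satisfying~\eqref{eq:cond}. Choose $0<\delta\le1$ so that Lemma~\ref{lem:Bou} holds for both lengths $N$ and $\lfloor\sqrt N\rfloor$. Fix an integer $s$ with $\delta s\ge t+1$.

Let $\bF$ and $\bN$ be the ultraproducts of $\F_p$ and $\{1,\dots,N\}$ along a nonprincipal ultrafilter. Thus $\bF$ is a field of characteristic zero. Finite products of these sets carry Loeb measure. Fubini's theorem holds for these measures~\cite{Kei}, and every bounded measurable function agrees almost everywhere with an ultralimit of uniformly bounded functions. Lemma~\ref{lem:Bou} and Parseval's identity give
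\begin{equation}\label{eq:two}
\E_{x,n}f(x)g(x+\xi\cdot u(n))=\E f\,\E g\qquad(\xi\in\bF^t\setminus\{0\}).
\end{equation}
By Fourier inversion we also have, uniformly in $z\in\F_p^t$,
\begin{equation}\label{eq:sums}
\Pr\bigl(u(n_1)+\dots+u(n_s)=z\bigr)=(1+o(1))p^{-t}.
\end{equation}

A bounded measurable function on $\bF$ is \emph{uniform} if all its Gowers seminorms vanish. We say that $V$ is \emph{controlled} if
$$\E_{x,n}\prod_{v\in V}f_v(x+v\cdot u(n))=0$$
for all bounded measurable $f_v$ of which at least one is uniform.

\begin{proposition}\label{prop:control}
Every finite separated set is controlled.
\end{proposition}

Suppose that this is false. Subsets of separated sets are separated, so we may fix a separated $V$ which is not controlled although all its proper subsets are. By~\eqref{eq:two} we have $|V|=k+1$ with $k\ge2$. After permuting coordinates, and changing the signs of $c_1$ and the first coordinate if necessary, some $v^*\in V$ has a larger first coordinate than every other point of $V$.

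We first find sets of exponents that are additively free in the first coordinate and have many additive relations in all the others. They are built from products, so that a small loss of rank in each factor accumulates. Below, an \emph{exponent} is an element of the ultrapower of $\Z$.

\begin{lemma}\label{lem:U}
There is a countable group $\cM$ of exponents, all of size $o(N)$, with the following property. For each $r\ge1$ it contains a set $\cU_r$ of size $s^r$ such that
\begin{enumerate}[(i)]
\item the elements $\theta_1^m$, $m\in\cU_r$, are linearly independent over $\Q$;
\item for each $i\ge2$, the elements $\theta_i^m$, $m\in\cU_r$, span a $\Q$-space of dimension at most $(s-1)^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work first in $\F_p$. Choose $1\le m_1,\dots,m_s\le\sqrt N$ independently and uniformly. By Fourier inversion, the equations
\begin{equation}\label{eq:rel}
\theta_i^{m_1}+\dots+\theta_i^{m_s}=0\qquad(2\le i\le t)
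\end{equation}
hold with probability $(1+o(1))p^{1-t}$. Let $(b_1,\dots,b_s)\in\F_p^s$ be nonzero. The probability that~\eqref{eq:rel} holds together with $\sum_jb_j\theta_1^{m_j}=0$ is at most
$$p^{-t}\bigl(1+p^{1-\delta}+p^{t-\delta s}\bigr).$$
The three terms come from the zero frequency, the other frequencies with $\xi_2=\dots=\xi_t=0$, and the remaining frequencies. So the conditional probability given~\eqref{eq:rel} is $O(p^{-\delta})$.

Hence, for any countable subfield of $\bF$, almost every solution of~\eqref{eq:rel} in the ultraproduct makes $\theta_1^{m_1},\dots,\theta_1^{m_s}$ linearly independent over that subfield. Choose solutions $(m_{j,1},\dots,m_{j,s})$ for $j=1,2,\dots$ in turn, each time using the field generated by the powers of $\theta_1$ already chosen. Let $\cM$ be generated by all the $m_{j,a}$ and put
$$\cU_r=\{m_{1,a_1}+\dots+m_{r,a_r}:\ 1\le a_j\le s\}.$$
Then (i) follows by induction on $r$. The span in (ii) is spanned by products from $r$ spaces, each of dimension at most $s-1$ by~\eqref{eq:rel}.
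\end{proof}

Let $\K\subset\bF$ be a countable field containing every $\theta_i^m$ with $m\in\cM$, and write $\Theta_m=\mathrm{diag}(\theta_1^m,\dots,\theta_t^m)$. Let $\Gamma$ be the group of finitely supported sequences $\gamma=(\gamma_1,\gamma_2,\dots)$ with $\gamma_l\in\K^t$. We call $\gamma$ a \emph{site} and $\gamma_l$ its $l$th \emph{block}. The site with $\xi$ in block $l$ and zero elsewhere is denoted $\xi^{(l)}$. The \emph{symmetries} of $\Gamma$ are generated by translations, by finite permutations of the blocks, and by the maps applying some $\Theta_m$, $m\in\cM$, to one block.

Let $\Omega$ be a compact metric space and $\nu$ a random Borel probability measure on $\Omega^\Gamma$. Let $X=(X_\gamma)$ be a sample from $\nu$, and write $X_W=(X_\gamma)_{\gamma\in W}$. Sets of sites are called independent if the corresponding subarrays are independent under $\nu$. We call $\nu$ a \emph{system} if the following hold.
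\begin{enumerate}
\item[(S1)] The law of $\nu$ is invariant under the symmetries.
\item[(S2)] Almost surely, any $k$ of the sets $\{\gamma:\gamma_1=v\}$, $v\in V$, are independent.
\item[(S3)] Almost surely, the sets $\{\gamma:\gamma_1=\dots=\gamma_s=\xi\}$, $\xi\in\K^t$, are independent.
\item[(S4)] For $\xi\ne0$ and square integrable $\Phi(\nu,X)$, the translates of $\Phi$ by $\xi^{(l)}$ converge weakly, as $l\to\infty$, to a translation invariant function.
\end{enumerate}
The limit in (S4) is necessarily $\E(\Phi\mid\cI)$, where $\cI$ is the $\sigma$-algebra of translation invariant events. Unless we say otherwise, expectations of functions of $X$ are taken with $\nu$ fixed. The conditions on $\nu$ that occur below are analytic, or countable Boolean combinations of analytic conditions, and so are measurable after completion.

An \emph{edge} in \emph{direction} $(l,m)$ is a family of sites $\gamma+(\Theta_mv)^{(l)}$, $v\in V$. We refer to $v$ as the \emph{position} of a site on the edge and to $l$ as the block of the edge. By (S1) and (S2), any $k$ sites of an edge are independent.

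\begin{lemma}\label{lem:system}
There is a system in which, with positive probability, the $k+1$ sites of some edge are not independent.
\end{lemma}

\begin{proof}
We condition on a version of the Host--Kra factors~\cite{HK,Sze}. Call a bounded function $f(x,\mathbf n)$ on $\bF\times\bN^b$ uniform if $f(\cdot,\mathbf n)$ is uniform for almost every $\mathbf n$. Let $\cB_b$ be the $\sigma$-algebra generated by the dual functions
$$\E_{h\in\bF^r}\prod_{\omega\in\{0,1\}^r\setminus\{0\}}g_\omega(x+\omega\cdot h,\mathbf n),$$
with $r\ge1$ and $g_\omega$ bounded. A product of dual functions of orders $r$ and $r'$ is a dual function of order $r+r'$. So their span is dense in $L^2(\cB_b)$, and the Gowers--Cauchy--Schwarz inequality shows that uniform functions satisfy $\E(f\mid\cB_b)=0$. The converse follows by pairing $f$ with its own dual functions.

It follows that these conditional expectations are consistent as $b$ increases. They also commute with the measure preserving maps
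$$x\mapsto x+\xi\cdot u(n_l),\qquad n_l\mapsto n_l+m\quad(m\in\cM),$$
and with permutations of the $n_l$, since all of these preserve uniformity.

Choose functions $f_v$, bounded by $1$, which show that $V$ is not controlled. Regard $F=(f_v)_{v\in V}$ as a map to a product $\Omega$ of closed discs, and put
$$X_\gamma=F\Bigl(x+\sum_l\gamma_l\cdot u(n_l)\Bigr).$$
For each $b$ take the conditional law, given $\cB_b$, of the variables $X_\gamma$ with $\gamma$ supported on the first $b$ blocks. These random measures are consistent and define the law of a random measure $\nu$ on $\Omega^\Gamma$. It satisfies (S1) because $u(n+m)=\Theta_mu(n)$.

For (S2), let $V'$ be a proper subset of $V$. Let $\varphi_v$, $v\in V'$, be bounded functions of $x,n_2,\dots,n_b$, one of which is uniform, and put $\varphi=\prod_v\varphi_v(x+v\cdot u(n_1))$. Then
$$\E_{\mathbf n}\|\varphi(\cdot,\mathbf n)\|_{U^r}^{2^r}=\E_{h,n_2,\dots,n_b}\E_{x,n_1}\prod_{v\in V'}\Delta_h\varphi_v(x+v\cdot u(n_1)).$$
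Almost every derivative of a uniform function is uniform, because
$$\E_{h\in\bF^r}\|\Delta_hf\|_{U^q}^{2^q}=\|f\|_{U^{q+r}}^{2^{q+r}}.$$
As $V'$ is controlled, $\varphi$ is therefore uniform. For general $\varphi_v$, split each into its conditional expectation on $\cB_b$ and a uniform part. We find that the conditional expectation of the product is the product of the conditional expectations, which is (S2).

The proof of (S3) is the same. In place of the control of $V'$ we use~\eqref{eq:sums} and the generalized von Neumann inequality
$$\Bigl|\E_{x\in\bF,\,z\in\bF^t}\prod_{j=1}^q\varphi_j(x+\xi_j\cdot z)\Bigr|\le\min_j\|\varphi_j\|_{U^q},$$
valid for distinct $\xi_j$ and $|\varphi_j|\le1$.

For (S4), let $\Phi,\Psi$ be bounded and depend only on the restrictions of $\nu$ and $X$ to sites supported on the first $b$ blocks. They are represented by functions of $x,n_1,\dots,n_b$. For $l>b$, equation~\eqref{eq:two} shows that the mean of $\Psi$ times the translate of $\Phi$ by $\xi^{(l)}$ is $\E_{\mathbf n}(\E_x\Phi)(\E_x\Psi)$. This is unchanged when $\Psi$ is translated, so (S4) follows by density.

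Finally, consider the $v$th component of $X_{v^{(1)}}$ for each $v\in V$. One of these has $\nu$-mean zero almost surely. Their product has nonzero $\nu$-mean with positive probability.
\end{proof}

\subsection{Sated systems}\label{sec:sated}
An \emph{extension} of $\nu$ is a system $\nu'$ with alphabet $\Omega'$, together with a continuous map $\pi:\Omega'\to\Omega$, such that the coordinatewise image $\pi_*\nu'$ has the same law as $\nu$. We write $X'$ for a sample from $\nu'$ and put $X=\pi X'$. The system $\nu$ is \emph{sated} if, in every extension, almost surely
\begin{equation}\label{eq:sated}
\E(\varphi(X)\mid X'_W)=\E(\varphi(X)\mid X_W)
\end{equation}
for all continuous $\varphi$ and all finite $W\subset\Gamma$.

\begin{lemma}\label{lem:sated}
Every system has a sated extension.
\end{lemma}

\begin{proof}
Given $(\varphi,W)$, define the energy of an extension as the average over $\nu'$ of $\|\E(\varphi(X)\mid X_W')\|_2^2$. This is bounded, and does not decrease under further extension.

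Construct a tower of extensions as follows. At each stage, list the pairs $(\varphi,W)$ with $\varphi$ in a countable dense set of continuous functions of that stage. Schedule the pairs so that each is treated infinitely often. At step $j$, pass to an extension whose energy for the scheduled pair is within $1/j$ of the supremum over all extensions of the current system.

The inverse limit of the alphabets is compact and metrizable, and the consistent laws define a random measure on its arrays. Properties (S1)--(S4) pass to the limit by density of the functions from finite stages. An extension of the limit extends every stage, so it cannot increase any listed energy. By Pythagoras' theorem~\eqref{eq:sated} holds for the listed pairs, and by density it holds for all pairs.
\end{proof}

\begin{lemma}\label{lem:condition}
Let $\nu'$ extend a sated system. Almost surely, if $W_1,\dots,W_q$ are independent under $\nu'$ and $\psi_j$ is a bounded function of $X'_{W_j}$, then
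$$\E\Bigl(\prod_j\psi_j\Bigm|X\Bigr)=\prod_j\E(\psi_j\mid X_{W_j}).$$
The random measure $\nu'(\,\cdot\mid X)$ is again a system.
\end{lemma}

\begin{proof}
By approximation we may take the $W_j$ finite, with union $W$. By~\eqref{eq:sated}, $X$ and $X'_W$ are conditionally independent given $X_W$. So we may condition on $X_W$ in place of $X$, and then the expectation factors by independence.

This gives (S2) and (S3) for $\nu'(\,\cdot\mid X)$. That measure is an equivariant function of $(\nu',X')$, so it also inherits (S1) and (S4).
\end{proof}

From now on, $\nu$ denotes a sated extension of the system in Lemma~\ref{lem:system}. It still has a dependent edge with positive probability.

Define the \emph{rows} $Y^v$, $v\in V$, by
$$Y^v_\gamma=X_{(v,\gamma_1,\gamma_2,\dots)}.$$
By (S1), the law under $\nu$ of each row is distributed as $\nu$. The law of $Y=(Y^v)_{v\in V}$ is a system with alphabet $\Omega^V$: its properties follow from those of $\nu$ applied to blocks $2,3,\dots$. It extends $\nu$ through each of its rows.

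\begin{lemma}\label{lem:rows}
Let $v\ne w$ and $Z=(Y^a)_{a\ne v,w}$. The conditional law of $Y$ given $Z$ is a system, and it extends $\nu$ through both $Y^v$ and $Y^w$.
\end{lemma}

\begin{proof}
Condition on the $k-1$ rows of $Z$ one at a time. By (S2), each remaining row is independent of those already fixed, so its law is unchanged. The current system therefore extends $\nu$ through each remaining row, and Lemma~\ref{lem:condition} permits the next step.
\end{proof}

\subsection{Exact relations}\label{sec:relations}
Consider an edge $e$ and denote its variables by $X_v$, $v\in V$. Fix positions $v\ne w$, and let $z$ be the tuple of the other variables. Define
$$P(z):L^2(X_v)\to L^2(X_w),\qquad P(z)f=\E(f(X_v)\mid X_w,z).$$
Each of $X_v$ and $X_w$ is independent of $z$. So $P(z)$ is a contraction between spaces that do not depend on $z$, and its adjoint is obtained by exchanging $v$ and $w$. For bounded $g$ put
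$$Q(z)=P(z)^*P(z),\qquad K_g=\E_z\,g(z)P(z).$$
The matrix entries of $K_g$ are $\E\,g(z)f(X_v)\overline{f'(X_w)}$. Since $X_v$ and $X_w$ are independent, Bessel's inequality shows that $K_g$ is Hilbert--Schmidt.

Let $\cK(e,v)$ be the family of all operators $K_{g'}^*K_g$, as $w,g,g'$ vary. It is closed under adjoints. Let $\cS(e,v)$ be the closed span of the functions
\begin{equation}\label{eq:active}
\E\Bigl(\prod_{w\ne v}\varphi_w(X_w)\Bigm|X_v\Bigr),\qquad\varphi_w\in C(\Omega).
\end{equation}
This space contains the ranges of the operators in $\cK(e,v)$, and its orthogonal complement is their common kernel. We also define the multilinear form
$$\lambda_e\bigl((f_v)_{v\in V}\bigr)=\E\prod_{v\in V}f_v(X_v).$$
By Cauchy--Schwarz and $k$-wise independence, it is bounded by $\prod_v\|f_v\|_2$.

Now let $e'$ be an edge in a different block, whose site in position $a$ is the site of $e$ in position $v$. The two edges span a grid indexed by $V\times V$. Through the site of $e'$ in position $c$ runs a translate of $e$, which has this site in position $v$. Denote its data by $z_c$, $P_c=P_c(z_c)$ and $Q_c=Q_c(z_c)$. Let $e''$ be the translate of $e'$ formed by the sites in position $w$ on these edges.

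\begin{lemma}\label{lem:grid}
Almost surely, every such grid has the following properties.
\begin{enumerate}[(i)]
\item For almost every $(z_c)$ and all $f_c$,
$$\lambda_{e'}\bigl(Q_af_a,(f_c)_{c\ne a}\bigr)=\lambda_{e''}\bigl((P_cf_c)_{c\in V}\bigr).$$
\item For $f\in\cS(e',a)$, the vector $Q(z)f$ is almost everywhere independent of $z$, and $Q(z)^2f=Q(z)f$.
\item For $T\in\cK(e,v)$ and $b\ne a$, applying $T$ in slot $a$ of $\lambda_{e'}$ has the same effect as applying some bounded operator in slot $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may assume that $e$ has direction $(1,0)$ and that $e'$, $e''$ lie in the rows $Y^v$, $Y^w$.

Let $f$ be a function of $Y^v_\gamma$ and consider its expectation given all the other rows. By Lemmas~\ref{lem:condition} and~\ref{lem:rows}, it depends on $Y^w$ only through $Y^w_\gamma$. This holds for every $w\ne v$, and these rows are independent. So the expectation depends only on $(Y^w_\gamma)_{w\ne v}$. Thus, given $Z$, conditional expectation between the two rows acts at a single site as $P_c$ or $P_c^*$.

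Place a function $f_a$ on $e'$ and functions $g_c$, $c\ne a$, on $e''$. Compute $\E(f_a\prod_{c\ne a}g_c\mid Z)$ by conditioning on $Y^w$, and then again by conditioning on $Y^v$. In the system of Lemma~\ref{lem:rows}, the $k$ sites with $c\ne a$ are independent. So Lemma~\ref{lem:condition} gives
\begin{equation}\label{eq:grid1}
\lambda_{e''}\bigl(P_af_a,(g_c)_{c\ne a}\bigr)=\lambda_{e'}\bigl(f_a,(P_c^*g_c)_{c\ne a}\bigr).
\end{equation}
Exchanging the rows gives
\begin{equation}\label{eq:grid2}
\lambda_{e'}\bigl(P_a^*g_a,(f_c)_{c\ne a}\bigr)=\lambda_{e''}\bigl(g_a,(P_cf_c)_{c\ne a}\bigr).
\end{equation}
Both identities hold with any position in the role of $a$. Taking $g_a=P_af_a$ in~\eqref{eq:grid2} proves (i).

The right side of (i) does not depend on the choice of $a$. Hence $Q_a$ in slot $a$ has the same effect as $Q_b$ in slot $b$. As $z_a$ and $z_b$ are independent, this effect is almost surely constant. This proves the first claim of (ii).

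By (i) and~\eqref{eq:grid1}, applying $Q_a$ in slot $a$ is also the same as applying $Q_c$ in all $k$ other slots. Move these operators back to slot $a$. We obtain $Q_af=Q_a^kf$ for $f\in\cS(e',a)$. Since $0\le Q_a\le1$ and $k\ge2$, the spectral measure of $f$ is supported on $\{0,1\}$. This completes (ii).

For (iii), let $(z_c')$ be a conditionally independent copy of $(z_c)$ given $(z_c)_{c\ne a,b}$, and write $P_c'=P_c(z_c')$. Any $k$ of the $z_c$ are independent, so $z_a$ and $z_a'$ are independent. By~\eqref{eq:grid2} and~\eqref{eq:grid1},
$$\lambda_{e'}\bigl(P_a'^*P_af_a,(f_c)_{c\ne a}\bigr)=\lambda_{e'}\bigl(f_a,(P_c^*P_c'f_c)_{c\ne a}\bigr).$$
For $c\ne a,b$ the operator on the right is $Q_c$, which can be moved to slot $b$. So $P_a'^*P_a$ in slot $a$ acts as $Q_b^{k-1}P_b^*P_b'$ in slot $b$. Multiply by $g(z_a)\overline{g'(z_a')}$ and integrate.
\end{proof}

We will twice use the following consequence of de Finetti's theorem. In an infinite exchangeable sequence with countably many possible values, almost surely each value that occurs does so infinitely often. Fix a dense sequence $\phi_1,\phi_2,\dots$ in $C(\Omega)$.

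\begin{lemma}\label{lem:commute}
Almost surely, at each site, the operators in the families $\cK(e,v)$ for all edges through that site commute with one another. Moreover, Lemma~\ref{lem:grid}(ii) holds for all $f\in\cS(e,v)$.
\end{lemma}

\begin{proof}
It is enough to consider the site $0$. Let $\cS$ be the closed span of all the spaces $\cS(e,v)$ there. We claim that, for any $l_0$, it is already spanned by those coming from blocks $l>l_0$.

Fix $m$, $v$, the functions $\varphi_w$ and $\eta>0$. Let $h_l$ be the function~\eqref{eq:active} for the edge in direction $(l,m)$ having $0$ in position $v$. Let $j_l$ be the least $j$ with $\|h_l-\phi_j\|_2<\eta$. By (S1) the sequence $(j_l)$ is exchangeable. So each $h_l$ is within $2\eta$ of infinitely many others. Taking countably many choices of the data proves the claim, and with it the second assertion.

Let $T,T'$ be two of the operators, and let $e'$ be an edge through $0$ in a sufficiently large block. By Lemma~\ref{lem:grid}(iii) we can move $T$ and $T'$ to two different slots of $\lambda_{e'}$, since $|V|\ge3$. Hence $TT'$ and $T'T$ have the same effect on $\lambda_{e'}$. The spaces $\cS(e',a)$ are closed under conjugation, so the range of $TT'-T'T$ is orthogonal to $\cS$. That range is also contained in $\cS$, so it is zero.
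\end{proof}

A \emph{relation} on an edge is a tuple of functions $\chi_v(X_v)$, $v\in V$, each of modulus one, whose product is almost surely constant.

\begin{lemma}\label{lem:relations}
The following hold almost surely.
\begin{enumerate}[(i)]
\item Each space $\cS(e,v)$ is spanned by members of relations on $e$.
\item Two members of relations at the same site, possibly from different edges, are proportional or orthogonal.
\item In a grid as above, suppose that $(\chi_c)$ is a relation on $e'$ and that $\chi_a$ belongs to a relation on $e$. Then each $\chi_c$ belongs to a relation on the corresponding translate of $e$. The members of these relations in position $w$ form a relation on $e''$.
\end{enumerate}
\end{lemma}

\begin{proof}
The family $\cK(e,v)$ consists of commuting compact operators and is closed under adjoints. So $\cS(e,v)$ has an orthonormal basis of joint eigenvectors. Let $\chi$ be any unit joint eigenvector outside the common kernel.

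Fix $w\ne v$. Since $K_{g'}^*K_g\chi=\langle K_g\chi,K_{g'}\chi\rangle\chi$, the operator $K_gK_g^*$ acts on the nonzero linear space $\{K_{g'}\chi\}_{g'}$ by
$$\psi\mapsto\langle\psi,K_g\chi\rangle K_g\chi.$$
These operators lie in $\cK(e,w)$, so they commute. This forces the space to be a line, spanned by a unit vector $\psi_w$, say. Also $K_g^*\psi_w\in\C\chi$ for every $g$. It follows that
$$P(z)\chi=\kappa(z)\psi_w,\qquad P(z)^*\psi_w=\overline{\kappa(z)}\chi$$
for a nonzero function $\kappa$. Hence $Q(z)\chi=|\kappa(z)|^2\chi$, and Lemma~\ref{lem:commute} gives $|\kappa|=1$.

Conditional expectation on the other variables thus preserves the norm of $\chi$, so
$$\chi(X_v)=\kappa(z)\psi_w(X_w)$$
almost surely. As $X_v$ and $X_w$ are independent, $|\chi|=|\psi_w|=1$. Such a factorization holds for every $w\ne v$, and these $k$ variables are independent. So $\chi$ is a constant multiple of $\prod_{w\ne v}\psi_w$. This proves (i).

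Every unit vector in the joint eigenspace of $\chi$ has modulus one, so this eigenspace is a line. Indeed, orthonormal $\chi,\chi'$ in it would satisfy $|\chi+\zeta\chi'|^2=2$ for $\zeta=1,i$, giving $\chi\overline{\chi'}=0$. Conversely, the definition of $P(z)$ shows that a member of a relation on $e$ is a joint eigenvector of $\cK(e,v)$ outside the common kernel. Its eigenspace is a line, so by Lemma~\ref{lem:commute} it is an eigenvector of every operator at its site. This proves (ii).

In (iii) we have $Q_a\chi_a=\chi_a$, so Lemma~\ref{lem:grid}(i) gives
$$\bigl|\lambda_{e''}\bigl((P_c\chi_c)_{c\in V}\bigr)\bigr|=1.$$
Each $\chi_c$ is therefore a joint eigenvector outside the common kernel for its translate of $e$. So it belongs to a relation there, with member $\chi_c'$ in position $w$. Since $P_c\chi_c$ is a unimodular multiple of $\overline{\chi_c'}$, the last display says that $\prod_c\chi_c'$ is constant.
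\end{proof}

\subsection{The group of moves}\label{sec:moves}
We now regard functions of modulus one as elements of an abelian group, modulo constants. If a product of independent such functions is constant, then each of them is constant. So the relations on an edge form a group which projects injectively to each position.

A \emph{character} is a nontrivial member of a relation, taken together with its site. For $v\ne w$, the \emph{move} $(l,m,v,w)$ is defined on a character $\chi$ if $\chi$ occupies position $v$ in a relation in direction $(l,m)$. It sends $\chi$ to the member in position $w$. Its inverse is $(l,m,w,v)$, and it displaces the site by $(\Theta_m(w-v))^{(l)}$.

At each site, a move is the restriction of an isomorphism between two groups of functions. By Lemma~\ref{lem:relations}(iii), moves $\tau,\tau'$ in different blocks satisfy
\begin{equation}\label{eq:commute}
\tau\chi\text{ and }\tau'\chi\text{ defined}\ \Longrightarrow\ \tau\tau'\chi\text{ and }\tau'\tau\chi\text{ defined and equal}.
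\end{equation}

The \emph{label} of $\chi$ is the least $j$ such that $\phi_j$ is within $L^2$-distance $1/2$ of a representative of $\chi$. By Lemma~\ref{lem:relations}(ii), different characters at one site have different labels.

The next lemma is where (S4) is used. It says that the moves look the same from every character in an orbit.

\begin{lemma}\label{lem:homog}
Let $\omega,\omega'$ be finite words in the moves. Put $\Phi(\chi)=1$ if $\omega\chi$ and $\omega'\chi$ are defined and equal, and $\Phi(\chi)=0$ otherwise. Almost surely, $\Phi(\tau\chi)=\Phi(\chi)$ whenever the move $\tau$ is defined on $\chi$.
\end{lemma}

\begin{proof}
Fix $\tau$, and suppose that $\omega,\omega',\tau$ use only the first $b$ blocks. For $n\ge0$, define $\tau_n$ and $\Phi_n$ by adding $nb$ to every block index. By~\eqref{eq:commute}, applied to $\tau_n$ and its inverse,
\begin{equation}\label{eq:off}
\Phi_i(\tau_n\chi)=\Phi_i(\chi)\qquad(i\ne n).
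\end{equation}

Suppose that the lemma fails. By (S1) there are labels $j,j'$ such that the following event $E_n$ has a probability $\eta>0$ which does not depend on $n$: the site $0$ has a character $\chi$ with label $j$, the character $\tau_n\chi$ is defined and has label $j'$, and $\Phi_n(\tau_n\chi)\ne\Phi_n(\chi)$.

Let $A$ be the binary sequence $(\Phi_i(\chi))_{i\ge0}$ for the character with label $j$ at $0$, or the zero sequence if there is none. Define $A'$ in the same way from $j'$. Let $A_n'$ be the translate of $A'$ by the displacement of $\tau_n$. By~\eqref{eq:off}, on $E_n$ the sequences $A$ and $A_n'$ differ in coordinate $n$ and nowhere else.

Let $\mu,\mu'$ be the conditional laws of $A,A'$ given $\cI$. Let $J$ be the set of atoms of $\mu+\mu'$ of mass at least $\eta/4$. This is a finite random set, invariant under translation. Only finitely many $n$ can be the sole coordinate at which two of its members differ. Hence
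$$\Pr(E_n,\ A\in J,\ A_n'\in J)\to0.$$
Next, fix $q$. For $n>q$, the sequences $A$ and $A_n'$ agree up to coordinate $q$ on $E_n$. So (S4) gives
\begin{align*}
\limsup_{n\to\infty}\Pr(&E_n,\ A\notin J)\\
&\le\E\,(\mu\times\mu')\{(\alpha,\alpha'):\ \alpha\notin J,\ \alpha_i=\alpha_i'\text{ for }i\le q\}.
\end{align*}
As $q\to\infty$, the right side tends to $\E\sum_{\alpha\notin J}\mu(\alpha)\mu'(\alpha)\le\eta/4$. The event $A_n'\notin J$ is handled in the same way. We conclude that $\eta\le\eta/2$, a contradiction.
\end{proof}

Say that a direction is \emph{available} for $\chi$ if some move in that direction is defined on $\chi$. The \emph{orbit} of $\chi$ is the set of characters that can be reached from it by moves.

\begin{lemma}\label{lem:group}
Almost surely, the following holds for every character $\chi$. All moves in directions available for $\chi$ are permutations of its orbit. In the group that they generate, every element with zero displacement is central.
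\end{lemma}

\begin{proof}
By Lemma~\ref{lem:homog} with $\omega=\omega'$, a move defined somewhere on the orbit is defined everywhere on it. If $\chi$ belongs to a relation in direction $(l,m)$, then each move in this direction is defined on a member of that relation. This proves the first claim. Lemma~\ref{lem:homog} also shows that two words which agree on $\chi$ agree on its whole orbit.

We may suppose that $\chi$ is the character with a given label at the site $0$. Let $\omega$ be a word with zero displacement, and let $\omega_n$ be its copies in disjoint sets of blocks, as in the last proof. Record the label of $\omega_n\chi$, or a special symbol if it is undefined. This gives an exchangeable sequence. So if $\omega\chi$ is defined, then $\omega_n\chi=\omega\chi$ for infinitely many $n$. For these $n$ the words $\omega_n$ and $\omega$ define the same permutation. By~\eqref{eq:commute}, $\omega_n$ commutes with any given move once $n$ is large.
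\end{proof}

\subsection{Proof of Theorem~\ref{thm:gowers}}\label{sec:count}
We first finish the proof of Proposition~\ref{prop:control}. The plan is to find many independent characters in a group which is generated at few sites.

Some edge is dependent with positive probability. By Lemma~\ref{lem:relations}(i), it then carries a nontrivial relation. Using (S1), we can therefore fix a label for which the event
\begin{quote}
the site $0$ has a character with this label, and the direction $(l,m)$ is available for it
\end{quote}
has a probability $\eta>0$ that does not depend on $l$ or $m\in\cM$. For fixed $m$ these events are exchangeable in $l$. By de Finetti's theorem and Jensen's inequality, they hold for all $l\le s$ with probability at least $\eta^s$.

Choose $r$ so large that
$$\eta^ss^r>S,\qquad\text{where }S=s(t-1)(s-1)^r.$$
Now average over $m\in\cU_r$. We obtain a realization of $\nu$ satisfying all the almost sure statements above, a character $\chi$ at $0$, and a set $M\subseteq\cU_r$ with $|M|>S$, such that $(l,m)$ is available for $\chi$ whenever $l\le s$ and $m\in M$.

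Let $G$ be the group generated by the moves in these directions. For $g\in G$, the first coordinate of block $l$ of its displacement is
$$\sum_{m\in M}h_{l,m}(g)\theta_1^m.$$
By Lemma~\ref{lem:U}(i), the integers $h_{l,m}(g)$ are unique. We call them the \emph{levels} of $g$.

Let $L$ be a large integer. Implied constants may now depend on everything except $L$. Fix $v_0\in V\setminus\{v^*\}$. For $\mathbf a\in\{0,\dots,L-1\}^M$ put
$$g_{\mathbf a}=\prod_{l\le s}\prod_{m\in M}(l,m,v_0,v^*)^{a_m},$$
with the factors in some fixed order. Its levels are nonnegative and $O(L)$. Each of the first $s$ blocks of its displacement equals
$$\sum_{m\in M}a_m\Theta_m(v^*-v_0),$$
and these vectors are distinct for distinct $\mathbf a$. By (S3), the characters $g_{\mathbf a}\chi$ lie at $L^{|M|}$ independent sites.

Let $B$ be the largest difference between first coordinates of points of $V$. For every $g\in G$ and every $\chi'$ in the orbit, the relation in direction $(l,m)$ reads
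$$g\chi'=\prod_{v\ne v^*}\bigl((l,m,v^*,v)g\chi'\bigr)^{-1}.$$
Each move on the right lowers $h_{l,m}$ by an amount between $1$ and $B$, and leaves the other levels unchanged. Start from the $g_{\mathbf a}$, and apply this identity as long as some level is at least $B$. We obtain a finite set $T\subset G$ such that
\begin{equation}\label{eq:span}
g_{\mathbf a}\chi'\in\langle T\chi'\rangle\qquad\text{for all }\mathbf a\text{ and all }\chi'\text{ in the orbit},
\end{equation}
where the brackets denote the generated group of functions. Each element of $T$ is a product of $O(L)$ moves and has all its levels in $[0,B)$.

We count the displacements of elements of $T$. There are $O(1)$ choices for the first coordinates of the blocks. By Lemma~\ref{lem:U}(ii), the remaining coordinates together lie in a ball of radius $O(L)$ in a fixed finitely generated abelian group of rank at most $S$. So there are $O(L^S)$ displacements. Let $T_0\subseteq T$ contain one element for each. Since $|M|>S$, we can fix $L$ with
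$$L^{|M|}\ge2|T_0|.$$
By Lemma~\ref{lem:group} we have $T\subseteq T_0C$, where $C$ is a finite set of central elements with zero displacement. We may assume that it contains the identity. Write $C^R$ for its $R$-fold product set. Then~\eqref{eq:span} gives
\begin{equation}\label{eq:span2}
g_{\mathbf a}C^R\chi\subseteq\langle T_0C^{R+1}\chi\rangle\qquad(R\ge0).
\end{equation}

Moves come from group isomorphisms, so all characters in the orbit have the same order $d$, with $2\le d\le\infty$. For a finite set $D$ of them, put
$$\rho(D)=\begin{cases}\log_d|\langle D\rangle|,&\text{if }d<\infty,\\ \operatorname{rank}\langle D\rangle,&\text{if }d=\infty.\end{cases}$$
This is monotone in $\langle D\rangle$ and subadditive, and it equals $1$ on a single character. It is additive over independent sites, because the corresponding groups form a direct sum. Also $\rho(gC^R\chi)=\rho(C^R\chi)$ for $g\in G$, since the characters in $C^R\chi$ share a site. Hence~\eqref{eq:span2} implies
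$$L^{|M|}\rho(C^R\chi)\le|T_0|\,\rho(C^{R+1}\chi).$$
By induction, and because the elements of $C$ commute,
$$2^R\le\rho(C^R\chi)\le|C^R|\le(R+1)^{|C|}.$$
This is false for large $R$, which proves Proposition~\ref{prop:control}.

If Theorem~\ref{thm:gowers} failed, there would be a sequence of examples with $p\to\infty$ and $|\Lambda_V|>\eta$, the $j$th of which has $\|f_v\|_{U^j}\le1/j$ for some $v$. The Gowers norms increase with their order, so one of the ultralimits $f_v$ would be uniform. This contradicts Proposition~\ref{prop:control}.\qed

\section{Exponential Progressions}

\subsection{Preliminaries}
We use the box inequality. Let $F$ be a function on $\F_p^r$, and let $b_1,\dots,b_r$ be weights bounded by $1$, with $b_i$ independent of the $i$th variable. Then
\begin{equation}\label{eq:box}
\Bigl|\E_hF(h)\prod_{i=1}^rb_i(h)\Bigr|^{2^r}\le\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}F(h^\omega),
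\end{equation}
where $\mathcal C$ is complex conjugation and $h^\omega=(h_1^{\omega_1},\dots,h_r^{\omega_r})$. This follows from $r$ applications of Cauchy--Schwarz; compare the removal of such weights in~\cite[Lemma~2.1]{KM}. The next lemma is the dual--difference interchange of Peluse and Prendiville~\cite{Pel2,PP}.

\begin{lemma}\label{lem:dual}
Let $|G(x,n)|\le1$ and $\Phi(x)=\E_nG(x,n)$. Let $A\subseteq\F_p^r$ and $\xi:\F_p^r\to\F_p$, and put $\partial\xi(h^0,h^1)=\sum_\omega(-1)^{|\omega|}\xi(h^\omega)$. Then
\begin{align*}
\Bigl(\E_h1_A(h)&\bigl|\E_x\Delta_h\Phi(x)\ep(\xi(h)x)\bigr|\Bigr)^{2^r}\\
&\le\E_{h^0,h^1}1_A(h^0)\bigl|\E_{x,n}\Delta_{h^0-h^1}G(x,n)\ep(\partial\xi(h^0,h^1)x)\bigr|,
\end{align*}
where differences are taken in $x$. If $\xi=\xi_1+\dots+\xi_r$ with $\xi_i$ independent of $h_i$, then
$$\E_h\bigl|\E_x\Delta_h\Phi(x)\ep(\xi(h)x)\bigr|^2\le\|\Phi\|_{U^{r+1}}^2.$$
\end{lemma}

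\begin{proof}
Every factor of $\Delta_h\Phi(x)$ other than $\Phi(x+h_1+\dots+h_r)$ omits some $h_i$. Remove the absolute value with a phase $\zeta(h)$ and expand this one factor as an average over $n$. For fixed $x,n$, apply~\eqref{eq:box} to
$$F(h)=\zeta(h)1_A(h)G(x+h_1+\dots+h_r,n)\ep(\xi(h)x).$$
H\"older's inequality and a shift of $x$ give the first bound.

The left side of the second bound equals
$$\E_{x,y}\E_h\Delta_h\Delta_y\Phi(x)\prod_{i=1}^r\ep(\xi_i(h)y).$$
By~\eqref{eq:box} with $F(h)=\Delta_y\Phi(x+h_1+\dots+h_r)$, this is at most $\E_y\|\Delta_y\Phi\|_{U^r}\le\|\Phi\|_{U^{r+1}}^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Write $V=\{v_0,\dots,v_k\}$ and $w_j(n)=(v_j-v_0)\cdot u(n)$. By taking an ultraproduct of putative counterexamples, it is enough to prove that
\begin{equation}\label{eq:limit}
\Lambda(f_0,\dots,f_k):=\E_{x,n}\prod_{j=0}^kf_j(x+w_j(n))=\prod_{j=0}^k\E f_j
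\end{equation}
for bounded ultralimits $f_j$ on $\bF$. A \emph{linear phase} is a function $\ep(\xi x)$ with $\xi\in\bF$. We show by induction on $q$ that~\eqref{eq:limit} holds when $f_{q+1},\dots,f_k$ are linear phases. The case $q=k$ is the theorem.

The vectors $v_j-v_0$, $j\ge1$, are linearly independent over $\bF$. So the case $q=0$ follows from Lemma~\ref{lem:Bou}.

Let $q\ge1$. If every $f_j$ with $j\ne q$ is constant, there is nothing to prove. By multilinearity we may therefore assume that one of them has mean zero, and that all the functions are bounded by $1$. Put
$$G(x,n)=\prod_{j\ne q}f_j(x+w_j(n)-w_q(n)),\qquad\Phi(x)=\E_nG(x,n).$$
Then $\Lambda=\E f_q\Phi$, and we must show that $\Phi=0$. By the induction hypothesis, all Fourier coefficients of $\Phi$ vanish. Thus $\|\Phi\|_{U^2}=0$.

We claim that, for $r\ge1$, if $\|\Phi\|_{U^{r+2}}>0$ then $\|\Phi\|_{U^{r+1}}>0$. Under this assumption $\|\Delta_h\Phi\|_{U^2}$ is bounded below on a set of $h\in\bF^r$ of positive measure. Choose a largest Fourier coefficient of $\Delta_h\Phi$ in each finite field. In the limit we obtain a function $\xi(h)$, a set $A$ of positive measure and $\eta>0$ with
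$$\bigl|\E_x\Delta_h\Phi(x)\ep(\xi(h)x)\bigr|\ge\eta\qquad(h\in A).$$
Apply the first part of Lemma~\ref{lem:dual}. The inner average on its right side is $\Lambda$ evaluated at the functions $\Delta_{h^0-h^1}f_j$ for $j\ne q$, with the linear phase of frequency $\partial\xi(h^0,h^1)$ in slot $q$. For $j>q$ these derivatives are constant. So, by the induction hypothesis, the average vanishes unless $\partial\xi(h^0,h^1)=0$.

We may therefore fix $h^1$ so that $\partial\xi(h^0,h^1)=0$ for a set of $h^0\in A$ of positive measure. On this set, $\xi$ agrees with a sum of functions each of which omits a variable. The second part of Lemma~\ref{lem:dual}, applied to that sum, proves the claim.

Hence $\Phi$ is uniform. Placing $\overline\Phi$ in slot $q$ and applying Proposition~\ref{prop:control} gives $\E|\Phi|^2=0$. This completes the induction.\qed

\section{Subgroups and Monomials}

\subsection{Proof of Theorem~\ref{thm:subgroup}}
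Let $t$ be the largest degree of the $P_j$, and let $V\subset\Z^t$ consist of the coefficient vectors of $0,P_1,\dots,P_k$. This set is affinely independent.

Take a subset with at least two elements, and let $d$ be the largest degree occurring in it. The nonzero coefficients of $Y^d$ in the subset are distinct. So either the largest coefficient is positive and occurs once, or the smallest is negative and occurs once. Thus $V$ is separated.

Let $g$ generate $\cH$, and take $c_i=1$, $\theta_i=g^i$ and $N=|\cH|$. The $\theta_i$ and their ratios have order at least $|\cH|/t$. So~\eqref{eq:cond} holds with $\varepsilon/2$ for large $p$, and Theorem~\ref{thm:main} applies.\qed

\subsection{Proof of Theorem~\ref{thm:monomial}}
Let $g$ be a primitive root, and take $t=k$, $\theta_i=g^{d_i}$ and $N=p-1$. Since $\ord g^d=(p-1)/\gcd(d,p-1)$, condition~\eqref{eq:cond} holds with $\varepsilon/2$ for large $p$. Apply Theorem~\ref{thm:main} to the origin and the standard basis vectors.\qed

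\end{document}
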